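\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[parfill]{parskip}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\disc}{disc}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[The $b$-function of the Discriminant]{The Bernstein-Sato $b$-function of the Discriminant of a Complex Reflection Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14F10, Secondary 20F55, 32S40}


\begin{abstract}
We compute the Bernstein-Sato polynomial of the discriminant of every finite complex reflection group, including the multiplicities of its roots. This completes Opdam's theorem for real reflection groups. Each multiplicity is read from a weight filtration, which is then determined by induction on parabolic subgroups.
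\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a non-constant polynomial on a complex affine space $Y$, with Weyl algebra $\cD$. Consider the polynomials $b(s)$ which occur in an equation
\begin{equation}\label{eqn-bernstein}
P f^{s+1} = b(s) f^s, \qquad P \in \cD[s].
\end{equation}
They form an ideal, non-zero by a theorem of Bernstein \cite{Bern}, whose monic generator is the \textit{Bernstein-Sato $b$-function} of $f$. Kashiwara showed that its roots are negative rational numbers \cite{Kas76}.

Take a finite complex reflection group $W \subset GL(V)$ of rank $n$, with degrees $d_1,\ldots,d_n$. The quotient $Y = V/W$ is an affine space, and the \textit{discriminant} $\Delta \in \bC[Y]$ is a reduced equation of the branch locus of $V \to Y$. We write $b_W$ for its $b$-function. When $W$ is real, Yano and Sekiguchi \cite{YS} conjectured, and Opdam \cite{Op89,Op93} proved by means of shift operators, that
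\begin{equation}\label{eqn-opdam}
b_W(s) = \prod_{i=1}^n \prod_{j=1}^{d_i-1} \Bigl(s + \frac12 + \frac{j}{d_i}\Bigr).
\end{equation}
Walters \cite{Wal} carried this method by radial reduction to the space of cyclic pairs, where the $b$-function is $(s+1)^n\, b_{S_n}(s+\frac12)$. Bapat and Walters \cite{BW} deduced from (\ref{eqn-opdam}) the strong topological monodromy conjecture for Weyl arrangements.

For complex groups the problem has remained open; see the survey \cite{Bud}. To our knowledge the answer was available only when the discriminant is that of a real group or is a plane curve. Denef and Loeser \cite{DL95} found the monodromy zeta function of $\Delta$ for all $W$. For the exceptional groups, the rational homology of the Milnor fiber has been found by computer, except for part of it in the case of $G_{34}$ \cite{CM,Mar,Gar}. These invariants concern eigenvalues of monodromy, and do not give the multiplicities of the roots.

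We determine $b_W$ for all $W$. For $d \geq 2$ put
\[
\beta_d(s) = \prod_{\substack{0<j<d \\ \gcd(j,d)=1}} \Bigl(s + \frac12 + \frac{j}{d}\Bigr).
\]

\begin{thm}\label{thm-main}
For every finite complex reflection group $W$,
\[
b_W(s) = \prod_{d \geq 2} \beta_d(s)^{m_W(d)},
\]
where $m_{W' \times W''} = m_{W'} + m_{W''}$ and the exponents are as follows.
\begin{enumerate}
\item[(a)] {\rm (Opdam)} If $W$ is real, $m_W(d)$ is the number of degrees divisible by $d$.
\item[(b)] If $W = G(e,e,n)$ with $n \geq 2$, then
\begin{equation}\label{eqn-series}
m_W(d) = \Bigl\lfloor \frac{n}{d} \Bigr\rfloor + \Bigl\lceil \frac{n-i}{d} \Bigr\rceil
\end{equation}
with $i = d/\gcd(d,e)$. The second term is omitted if $\gcd(d,e)=1$.
\item[(c)] If $W = G(re,e,n)$ with $r,n \geq 2$, then (\ref{eqn-series}) holds with $i$ the least non-negative solution of $ie+1 \equiv d/2 \pmod d$. The second term is omitted if $d$ is odd or there is no solution.
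\item[(d)] The following exceptional groups have the $b$-functions shown.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|l}
G_{12} & \beta_2\, \beta_3\, \beta_{12} \\
G_{13} & \beta_2^2\, \beta_{18} \\
G_{22} & \beta_2\, \beta_{30} \\
G_{24} & \beta_2^3\, \beta_3\, \beta_4\, \beta_6\, \beta_{14} \\
G_{27} & \beta_2^3\, \beta_3\, \beta_4\, \beta_5\, \beta_6\, \beta_{10}\, \beta_{30} \\
G_{29} & \beta_2^4\, \beta_3\, \beta_4^2\, \beta_5\, \beta_6\, \beta_8\, \beta_{10}\, \beta_{20} \\
G_{31} & \beta_2^4\, \beta_3\, \beta_4\, \beta_5\, \beta_6\, \beta_{10}^2\, \beta_{30} \\
G_{33} & \beta_2^5\, \beta_3^2\, \beta_4^2\, \beta_5\, \beta_6\, \beta_9\, \beta_{10}\, \beta_{18} \\
G_{34} & \beta_2^6\, \beta_3^4\, \beta_4^2\, \beta_5\, \beta_6^2\, \beta_7\, \beta_8\, \beta_9\, \beta_{10}\, \beta_{12}\, \beta_{14}\, \beta_{18}\, \beta_{21}\, \beta_{42}
\end{array}
\]
\end{enumerate}
Every other irreducible group has the same discriminant as one of these, by the list (\ref{eqn-list}).
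\end{thm}

Thus (\ref{eqn-opdam}) does not extend to complex groups. For $G_{34}$ it would predict degree $126$, whereas $b_W$ has degree $86$. For $G_{31}$ the factor $\beta_{30}$ occurs although $30$ divides no degree.

Our argument has three steps, and constructs no operator $P$. First, we confine the roots to an open interval of length one. It follows that $m_W(d)$ is the size of the largest Jordan block of monodromy on the nearby cycles of $\Delta$, for the eigenvalue $-e^{2\pi i/d}$. Equivalently, it is the length of a weight filtration.

Second, we show that this length exceeds the maximum over the proper parabolic subgroups by at most one, and we develop two Euler characteristic counts which detect the increase. These settle the infinite series.

Third, we treat six exceptional groups. This step is case by case. It uses published tables of parabolic subgroups, but no machine computation of our own.

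Several ingredients are borrowed. The link between Jordan blocks and weights is due to Gabber and Saito \cite{BB,Sai}. L\H{o}rincz and Yang \cite{LY} have recently related it to the $b$-functions of high powers of an arbitrary function. Lemma \ref{lem-euler} is the method of \cite{DL95}, and Lemma \ref{lem-level} extends the use of the quadratic invariant in \cite{DL98}. The passage from $G(2e,e,n)$ to type $B$ with twisted coefficients appears in \cite{CM}.

Section \ref{sec-groups} collects facts about reflection groups. The first step is Section \ref{sec-weights}. The second occupies the end of that section and Sections \ref{sec-euler} and \ref{sec-B}, and the third is Sections \ref{sec-exc} and \ref{sec-34}. Two lemmas are proved in the Appendix (Section \ref{sec-app}).

\section{Discriminants and Parabolic Subgroups}\label{sec-groups}

Our references are \cite{LT,OT}. Every irreducible group has, in suitable coordinates, the discriminant of a group generated by reflections of order two \cite{Ban,OS,Bes}. Cyclic groups have the discriminant of $A_1$, and the other identifications are
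\begin{equation}\label{eqn-list}
\begin{gathered}
G(re,e,n) \sim G(2e,e,n)\ \ (r \geq 2), \quad G_{25} \sim A_3, \quad G_{26} \sim B_3, \quad G_{32} \sim A_4,\\
G_4, G_8, G_{16} \sim A_2, \quad G_5, G_{10}, G_{18} \sim B_2, \quad G_6, G_9, G_{17} \sim I_2(6),\\
G_{20} \sim I_2(5), \quad G_{14} \sim I_2(8), \quad G_{21} \sim I_2(10),\\
G_7, G_{11}, G_{19} \sim G(4,2,2), \quad G_{15} \sim G(8,4,2).
\end{gathered}
\end{equation}
The discriminants of $G_{12}$, $G_{13}$, $G_{22}$ are $x^3+y^4$, $x^3+xy^3$, $x^3+y^5$. Their rows in Theorem \ref{thm-main} are instances of the classical formula for weighted homogeneous isolated singularities \cite{Yano}.

From now on all reflections of $W$ have order two, and $V^W = 0$ unless we say otherwise. Let $N$ be the number of reflections and $J$ the product of the linear forms defining their mirrors. Up to constants, $J$ is the Jacobian of $V \to Y$ and $\Delta = J^2$. Also $\sum d_i = N+n$. The group $\bC^*$ acts on $Y$ with weights $d_i$ and kernel $\mu_z$, where $z = \gcd(d_i)$. We put $Y^\circ = \{\Delta \neq 0\}$.

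A \textit{flat} $X$ is an intersection of mirrors. Its pointwise stabilizer $W_X$ is a \textit{parabolic subgroup}, which we regard as a reflection group on $V/X$, with orbit space $Y_X$ and discriminant $\Delta_X$. The \textit{type} of $X$ is that of $W_X$. The group $C_X = N_W(W_X)/W_X$ acts freely on the set $X^\circ$ of points with stabilizer $W_X$. The varieties $S_X = X^\circ/C_X$ stratify $Y$, and $X/C_X \to \overline{S}_X$ is finite and birational. Near a point of $S_X$ there is an analytic isomorphism
\begin{equation}\label{eqn-slice}
(Y,\Delta) \cong (X \times Y_X,\ \text{unit} \cdot \Delta_X).
\end{equation}

We take the following data from \cite[Appendices B and C]{OT} and \cite{MT}. Codegrees are denoted $d_i^*$.
\[
\begin{array}{c|l|l|l}
W & \text{degrees} & \text{codegrees} & \text{maximal parabolic subgroups}\\ \hline
G_{24} & 4,6,14 & 0,8,10 & A_2,\ B_2\\
G_{27} & 6,12,30 & 0,18,24 & A_2,\ B_2,\ I_2(5)\\
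G_{29} & 4,8,12,20 & 0,8,12,16 & A_1 A_2,\ A_3,\ B_3,\ G(4,4,3)\\
G_{31} & 8,12,20,24 & 0,12,16,28 & A_1 A_2,\ A_3,\ G(4,2,3)\\
G_{33} & 4,6,10,12,18 & 0,6,8,12,14 & A_1 A_3,\ A_4,\ D_4,\ G(3,3,4)\\
G_{34} & 6,12,18,24,30,42 & 0,12,18,24,30,36 & A_1 A_4,\ A_2 A_3,\ A_1 G(3,3,4),\\
 & & & A_5,\ D_5,\ G(3,3,5),\ G_{33}
\end{array}
\]
In each of these groups all reflections are conjugate. In $G_{31}$ and $G_{33}$, parabolic subgroups of the same type are conjugate, and this also holds in $G_{34}$ in rank at most four. We need three more facts. In them, ``line'' and ``plane'' refer to flats.
\begin{enumerate}
\item[(P1)] In $G_{31}$ every line has $C_X = \mu_4$. A plane of type $A_2$ has $|C_X| = 24$, and contains three lines of type $A_1A_2$, three of type $G(4,2,3)$ and six of type $A_3$. On a plane of type $G(4,2,2)$ the group $C_X$ acts as $G_8$. The lines in this plane are the mirrors of $G_8$, and have type $G(4,2,3)$.
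\item[(P2)] In $G_{33}$ a line of type $D_4$ has $C_X = \mu_6$. On a plane of type $G(3,3,3)$ the group $C_X$ acts as $G_4$. The lines in this plane are the mirrors of $G_4$, and have type $G(3,3,4)$.
\item[(P3)] In $G_{34}$ every line has $C_X = \mu_6$. On a flat of type $G(3,3,3)$ the group $C_X$ acts as $G_{26}$. The planes in this flat are the mirrors of $G_{26}$, and those of order three have type $G(3,3,4)$.
\end{enumerate}

\section{Roots and Weights}\label{sec-weights}

\begin{prop}\label{prop-interval}
The roots of $b_W$ lie in the open interval $(-\frac32,-\frac12)$.
\end{prop}
\begin{proof}
The density $|\Delta|^{-2\alpha}|dy|^2$ pulls back to a constant multiple of $|J|^{2-4\alpha}|dx|^2$ on $V$. This is locally integrable for $\alpha$ slightly larger than $\frac12$. So the log canonical threshold of $\Delta$ exceeds $\frac12$, and its negative is the largest root of $b_W$ \cite[Theorem 10.6]{Kol}.

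The discriminant is a free divisor \cite[Chapter 6]{OT}, and it is locally quasi-homogeneous by (\ref{eqn-slice}). For such divisors Narv\'aez Macarro \cite{NM} proved that $b(s) = \pm b(-s-2)$. This gives the lower bound.
\end{proof}

Let $\cL$ be a local system of rank one and finite order on $Y^\circ$, and let $j$ be the inclusion of $Y^\circ$ in $Y$. The perverse sheaf
\[
K = K(W,\cL) = Rj_* \cL[n]
\]
is a summand of a complexified mixed Hodge module. Let $K_{\leq k}$ be its part of weight at most $n+k$, and $K_k = K_{\leq k}/K_{\leq k-1}$. Let $\psi$ be the perverse sheaf of unipotent nearby cycles of $\cL$ along $\Delta$, and $\Lambda$ the logarithm of its monodromy.

We use the following results of \cite{Sai}; see also \cite{BB}. Each $K_k$ is semisimple, $K_k = 0$ for $k<0$, and $K_0$ is the intermediate extension of $\cL[n]$. The quotient $K/K_0$ is the cokernel of $\Lambda$, with a Tate twist by $-1$. The weight filtration of $\psi$ is the monodromy filtration centered at $n-1$. Hence for $k \geq 1$ the sheaf $K_k$ is the primitive part belonging to Jordan blocks of size $k$. In particular $[\psi] = \sum_k k\,[K_k]$ in the Grothendieck group, and
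\[
m(W,\cL) := \max\{k \mid K_k \neq 0\} = \min\{k \mid \Lambda^k = 0\}.
\]

Given $d \geq 1$, we fix the notation
\[
q = e^{2\pi i/d}, \qquad t = -q.
\]
Let $\cL_t$ have monodromy $t$ around each component of the discriminant, and define $m_W(d) = m(W,\cL_t)$. The local system is $\cL_t$ whenever no other is named.

\begin{prop}\label{prop-b-m}
We have $b_W = \prod_{d\geq 2} \beta_d^{m_W(d)}$ and $m_W(1) = 0$.
\end{prop}
\begin{proof}
Let $M = \cD[s]\Delta^s$, and let $T$ be the shift $s \mapsto s+1$. The submodules $T^kM$, $k \in \bZ$, form a good filtration of $\bC[Y^\circ][s]\Delta^s$, and $s$ has minimal polynomial $b_W(s+k)$ on $T^kM/T^{k+1}M$. By Proposition \ref{prop-interval} the roots of $b_W$ lie in the set of representatives $[-\frac32,-\frac12)$ of $\bQ/\bZ$. So this is the Kashiwara-Malgrange filtration for that set of representatives. By \cite{Kas83,Mal}, $M/TM$ corresponds to the nearby cycles of $\bC_Y$ along $\Delta$, with monodromy $\exp(\pm 2\pi i s)$.

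Thus for rational $\alpha \in (\frac12,\frac32]$, the multiplicity of $-\alpha$ in $b_W$ is the nilpotency order of the logarithm of monodromy for the eigenvalue $e^{\mp 2\pi i\alpha}$. The nearby cycles are defined over $\bQ$, so this depends only on the order $d$ of $-e^{2\pi i \alpha}$. It therefore equals $m_W(d)$. The case $\alpha = \frac32$ gives $m_W(1)=0$.
\end{proof}

By a \textit{constituent} we mean a simple subquotient. We write $\bC_0$ for the skyscraper sheaf at the origin, and $\IC(S,\cM)$ for the intersection complex of a local system $\cM$ on a stratum $S$. By (\ref{eqn-slice}), $\cL$ induces a local system on each $Y_X^\circ$. Let $m'$ be the maximum of $m(W_X)$ over the proper parabolic subgroups. Let $\tau$ be the monodromy of $\cL$ along a generic orbit of $\bC^*/\mu_z$. For $\cL_t$ we have $\tau = t^{2N/z}$.

\begin{lem}\label{lem-basic}
Write $m = m(W,\cL)$.
\begin{enumerate}
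\item[(a)] $K_k(W' \times W'') = \bigoplus_{i} K_i(W') \boxtimes K_{k-i}(W'')$. So $m$ is additive.
\item[(b)] Near a point of $S_X$ we have $K_k \cong \bC_X[\dim X] \boxtimes K_k(W_X)$. Hence $K_k$ is a sum of sheaves $\IC(S_X,\cM_X)$, where the rank of $\cM_X$ is the multiplicity of $\bC_0$ in $K_k(W_X)$.
\item[(c)] For $y \in S_X$, the loop $\theta \mapsto e^{2\pi i \theta/z} \cdot y$ acts on $\cM_X$ by the scalar $\tau$. If $\tau \neq 1$, then $\bC_0$ is not a constituent of $K$.
\item[(d)] $m' \leq m \leq m'+1$, and $K_{m'+1}$ is a sum of copies of $\bC_0$. If $\tau \neq 1$, then $m = m'$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (a) is the K\"unneth formula, and (b) follows from (\ref{eqn-slice}).

The pullback of $\cL$ under the action map of $\bC^*/\mu_z$ is the external product of $\cL$ with the rank one local system of monodromy $\tau$. The same then holds for $K$, by smooth base change, and for its constituents. This gives (c).

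By (b) we have $m \geq m'$, and $K_k$ is supported at the origin for $k>m'$. The image of $\Lambda^{m'}$ is also supported at the origin. So $\Lambda^{m'}$ factors through the largest such quotient of $\psi$, which is the stalk $H^0(\psi)_0$. Since $\Delta$ is weighted homogeneous, the monodromy on this stalk has finite order, and $\Lambda$ acts on it by zero. Hence $\Lambda^{m'+1} = 0$. The last assertion follows from (c).
\end{proof}

For a complex $\cF$ let $\chi_0(\cF)$ be the Euler characteristic of its stalk at the origin. We record a standard consequence of Deligne's construction, applied on the cone $X/C_X$. If $\cF = \IC(S_X,\cM)$ and $r = \dim X \geq 1$, then $\cF_0$ lies in degrees $-r,\ldots,-1$, and
\begin{equation}\label{eqn-stalk}
H^{-r}(\cF)_0 = H^0(S_X,\cM), \qquad H^{1-r}(\cF)_0 \subset H^1(U,\cM) \quad (r \geq 2).
\end{equation}
Here $U$ may be any smooth dense $\bC^*$-stable open subset of $X/C_X \setminus \{0\}$ on which $\cM$ defines a local system.

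Put $\nu(W) = 2N/d - n$. The proof of the next lemma is postponed to Section \ref{sec-app}.

\begin{lem}\label{lem-degree}
Let $d \geq 2$ and $K = K(W,\cL_t)$.
\begin{enumerate}
\item[(a)] If $\bC_0^{\oplus a}$ is a quotient of $K$, then $a$ is at most the dimension of the space of invariants of $W$ of degree $\nu(W)$.
\item[(b)] Let $X$ be a line with $\nu(W_X) = 0$. If the constant sheaf $\bC_{S_X}[1]$ is a quotient of $K$ on $Y \setminus \{0\}$, then $|C_X|$ divides $\nu(W)$.
\end{enumerate}
\end{lem}

\section{Euler Characteristics}\label{sec-euler}

Define
\[
\eta(W) = \eta(W,\cL) = \sum_k k\, \chi_0(K_k) = \chi_0(\psi).
\]
If $W \neq 1$ then $\chi_0(K) = \pm\chi(Y^\circ) = 0$. So Lemma \ref{lem-basic}(a) shows that $\eta$ vanishes on reducible groups. By Lemma \ref{lem-basic}(d),
\begin{equation}\label{eqn-first}
m' = 0 \quad \Longrightarrow \quad K_1 = \bC_0^{\oplus \eta(W)}.
\end{equation}

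Let $Y_j \subset Y^\circ$ consist of the points whose isotropy group in $\bC^*$ is exactly $\mu_j$, and put $u(j) = \chi(Y_j/\bC^*)$. Let $\tau_j$ be the monodromy of $\cL$ along the orbits in $Y_j$. For $\cL_t$ it is $t^{2N/j}$. A bracket $[\,\cdot\,]$ around a statement will denote $1$ if it holds and $0$ if not.

\begin{lem}\label{lem-euler}
We have $\eta(W) = (-1)^{n-1} \sum_j u(j)\, [\tau_j = 1]$. This also holds if $V^W \neq 0$.
\end{lem}
\begin{proof}
The stalk $\psi_0$ is the unipotent part of $H^*(\Delta^{-1}(1),\cL)$, shifted by $n-1$. The monodromy is induced by the action of $e^{2\pi i/2N}$ and has finite order. Its invariants are $H^*(Y^\circ/\bC^*, p_*\cL)$, where $p$ is the quotient map. The stalk of $p_*\cL$ at an orbit has dimension one if $\cL$ is trivial along that orbit, and is zero otherwise.
\end{proof}

For irreducible $W$ the numbers $u(j)$ are given by the theory of regular elements \cite{DL95}, \cite[Chapter 11]{LT}. The group $\mu_j$ fixes a point of $Y^\circ$ exactly when $j$ divides as many degrees as codegrees. The fixed locus is then the regular orbit space of an irreducible reflection group, whose degrees and codegrees are those of $W$ divisible by $j$. The projectivized mirror complement of that group has Euler characteristic $\prod(-d_i^*)$, taken over its non-zero codegrees. Counting orbits in it gives, for such $j$,
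\begin{equation}\label{eqn-u}
\sum_{j \mid k} \frac{u(k)}{k} = \prod_{j \mid d_i^*,\ d_i^* \neq 0} (-d_i^*) \Big/ \prod_{j \mid d_i} d_i .
\end{equation}
Solving this triangular system yields the following values.
\begin{equation}\label{eqn-eta-exc}
\begin{array}{c|c|c|l}
W & u(j)=1 & u(j)=-1 & \eta(W)\\ \hline
G_{24} & 6,14 & & [t^7=1]+[t^3=1]\\
G_{27} & 6,30 & & [t^{15}=1]+[t^3=1]\\
G_{29} & 20 & 4 & [t^{20}=1]-[t^4=1]\\
G_{31} & 20,24 & 8,12 & [t^{15}=1]+[t^{10}=1]-[t^6=1]-[t^5=1]\\
G_{33} & 10,18 & & [t^9=1]+[t^5=1]\\
G_{34} & 42 & 6 & [t^{42}=1]-[t^6=1]
\end{array}
\end{equation}
All other $u(j)$ vanish.

The terms $\chi_0(K_k)$ may have either sign. Our second count has only non-negative terms.

\begin{lem}\label{lem-level}
Let $f \in \bC[V]^W$ be homogeneous of degree $D \geq 2$, with no critical point in $V$ except $0$. There are positive integers $\kappa_X$, and an additive function $\phi \geq 0$ on subquotients of $K$ with $\phi(\bC_0) = 1$, such that
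\[
\sum_k \phi(K_k) = \kappa_V = \prod_{i=1}^n \frac{d_i^*+D}{d_i}, \qquad
\sum_k k\, \phi(K_k) = \sum_X \kappa_X\, \eta(W_X).
\]
The last sum is over the $W$-orbits of flats. If $W$ is real and $f$ is the invariant quadratic form, then $\kappa_X$ is the number of sets of simple reflections generating a conjugate of $W_X$.
\end{lem}
\begin{proof}
At a point $x$ of a flat $X$, the covector $df_x$ is fixed by $W_X$. So it vanishes as soon as its restriction to $X$ does. Hence $f|_X$ has no critical point except $0$.

Regard $f$ as a function on $Y$, and let $\cF$ be a subquotient of $K$. By (\ref{eqn-slice}), the perverse sheaf of vanishing cycles of $\cF$ along $f$ is supported at the origin. Let $\phi(\cF)$ be its dimension. Then $\phi$ is additive, and by homogeneity
\[
\phi(\cF) = \chi_0(\cF) - \chi(f^{-1}(1),\cF).
\]

For every flat $Z$, Milnor's formula gives $\chi(Z \cap f^{-1}(1)) = 1-(1-D)^{\dim Z}$. Let $P_X$ be the characteristic polynomial of the arrangement induced on $X$. By M\"obius inversion, $\chi(X^\circ \cap f^{-1}(1)) = -P_X(1-D)$ for $X \neq 0$. Therefore
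\[
\phi(\cF) = \sum_X \kappa_X\, (-1)^{\dim X} \chi(\cF_y), \qquad \kappa_X = \frac{(-1)^{\dim X} P_X(1-D)}{|C_X|},
\]
with $y \in S_X$. The number $\kappa_X$ is an integer, because $C_X$ acts freely on $X^\circ$. It is positive, because the coefficients of $P_X$ alternate in sign.

Now apply Lemma \ref{lem-basic}(b). For $\cF = K$ only $X=V$ contributes, and $P_V(x) = \prod(x-d_i^*-1)$. For the class $\sum k[K_k]$, the flat $X$ contributes $\kappa_X \eta(W_X)$.

In the real case, $(-1)^{\dim X}P_X(-1)$ counts the faces of the Coxeter arrangement which span $X$. The orbits of faces correspond to the sets of simple reflections.
\end{proof}

\section{Reduction to Type $B$}\label{sec-B}

The orbit space of $B_n$ has coordinates $E_1,\ldots,E_n$, the elementary symmetric functions of $y_i = x_i^2$. Its discriminant is $E_n \cdot \disc(y)$. For a root of unity $\ep$, let $\cL_{t,\ep}$ have monodromy $t$ around $\disc = 0$ and $\ep$ around $E_n = 0$. We write $K(\ep) = K(B_n,\cL_{t,\ep})$. For this sheaf,
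\begin{equation}\label{eqn-tau-B}
\tau = t^{n(n-1)} \ep^n .
\end{equation}

\begin{prop}\label{prop-B}
For $d \geq 2$ we have
\begin{align*}
\eta(A_{n-1}) &= [d \mid n] - [d \mid n-1], & m_{A_{n-1}}(d) &= \lfloor n/d \rfloor,\\
\eta(B_n,\cL_{t,\ep}) &= [\ep q^{n-1} = 1], & m(B_n,\cL_{t,\ep}) &= \lfloor n/d \rfloor + \#\{0 \leq i < n \mid \ep q^i = 1\}.
\end{align*}
\end{prop}
\begin{proof}
For $B_n$ the possible isotropy groups are $\mu_{2n/r}$ with $r \mid n$. Equation (\ref{eqn-u}) reads $\sum_{r' \mid r} r'\, u(2n/r') = (-1)^{r-1}$. So $u(2n) = 1$, $u(n) = -1$ if $n$ is even, and the other values vanish. As $\tau_{2n/r} = (t^{n-1}\ep)^r$, Lemma \ref{lem-euler} gives $\eta(B_n,\cL_{t,\ep}) = [\ep q^{n-1}=1]$.

Next let $S_n$ act on $\bC^n$, so that its invariant $\eta$ is $-\eta(A_{n-1})$. Its space $Y^\circ$ is the disjoint union of those of $B_n$ and $B_{n-1}$, according to whether $E_n$ vanishes. On the two pieces, $\cL_t$ restricts to $\cL_{t,1}$ and $\cL_{t,t^2}$. The sum in Lemma \ref{lem-euler} is additive over the pieces, so $-\eta(A_{n-1}) = [q^{n-1}=1] - [q^n=1]$.

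For a real group $W$ with a local system, let $\ell(W) = \sum_I \eta(W_I)$, where $I$ runs over the connected subdiagrams of the Coxeter diagram. Apply Lemma \ref{lem-level} to the quadratic form. Since $\kappa_V = 1$, there is exactly one $k$ with $\phi(K_k) \neq 0$, and it equals $\ell(W)$. Thus $m(W) \geq \ell(W)$.

Conversely, let $m = m(W)$. By Lemma \ref{lem-basic}(b), $\bC_0$ is a constituent of $K_m(W_X)$ for some $X$. Since $\phi(\bC_0)=1$, this forces $m = \ell(W_X)$. We conclude that
\begin{equation}\label{eqn-real}
m(W) = \max_X \ell(W_X).
\end{equation}
Now
\begin{align*}
\ell(A_{n-1}) &= \sum_{k=2}^n (n-k+1)\bigl([d \mid k]-[d \mid k-1]\bigr) = \lfloor n/d \rfloor,\\
\ell(B_n) &= \ell(A_{n-1}) + \sum_{k=1}^n [\ep q^{k-1}=1].
\end{align*}
A parabolic subgroup is a product of symmetric groups $S_{n_i}$ and at most one $B_k$, with $k + \sum n_i = n$. So the maximum in (\ref{eqn-real}) is attained at $W$.
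\end{proof}

\begin{remark}
For any real group with the local system $\cL_t$, \cite[Theorem 3.1]{DL98} says that $\ell(W)$ is the number of degrees divisible by $d$. This number is the largest dimension of a $q$-eigenspace of an element of $W$, so it cannot increase on passing to a parabolic subgroup. Hence (\ref{eqn-real}) also gives a topological proof of (\ref{eqn-opdam}).
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm-main}, parts (b) and (c)]
For $W = G(e,e,n)$ put $y_i = x_i^e$ and $p = x_1\cdots x_n$. For $W = G(2e,e,n)$ put $y_i = x_i^{2e}$ and $p = (x_1 \cdots x_n)^2$. In both cases $Y$ has coordinates $E_1,\ldots,E_{n-1},p$, and $p^e = E_n$. So there is a cyclic cover $\pi$ of degree $e$ from $Y$ to the orbit space of $B_n$, branched along $E_n=0$. The discriminant of $W$ is $\disc(y)$ in the first case and $p \cdot \disc(y)$ in the second. Decomposing under the covering group gives
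\begin{equation}\label{eqn-push}
\begin{aligned}
\pi_* K(G(e,e,n)) &= K(S_n \text{ on } \bC^n) \oplus \bigoplus_{\ep^e=1,\ \ep \neq 1} K(\ep),\\
\pi_* K(G(2e,e,n)) &= \bigoplus_{\ep^e = t} K(\ep).
\end{aligned}
\end{equation}
Since $\pi$ is finite, $\pi_*$ is exact, faithful and compatible with weights. So $m_W(d)$ is the largest value of $m$ on the summands.

By Proposition \ref{prop-B}, this value exceeds $\lfloor n/d\rfloor$ only if $\ep = q^{-i}$ with $0 \leq i<d$. The excess is then $\lceil (n-i)/d \rceil$. In the first case the condition on $i$ is that $i \neq 0$ and $d \mid ie$. In the second it is that $q^{ie+1} = -1$. The least such $i$ gives (\ref{eqn-series}).
\end{proof}

The decomposition (\ref{eqn-push}) also gives
\begin{equation}\label{eqn-eta-series}
\eta(G(e,e,n)) = [d \mid e(n-1)] - [d \mid n], \qquad \eta(G(2e,e,n)) = [q^{e(n-1)+1} = -1].
\end{equation}
For $n \geq 3$, the stratum of the line $x_1 = \cdots = x_{n-1} = 0$ is the punctured $E_1$-axis. It is mapped by $\pi$ isomorphically onto a free orbit of $\bC^*/\mu_2$. By Lemma \ref{lem-basic}(c), the monodromy along this stratum of the summand $K(\ep)$ is therefore (\ref{eqn-tau-B}).

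We will need the following cases of the theorem.
\[
\begin{array}{l|l@{\qquad}l|l}
G(4,4,3) & \beta_2^2\beta_3\beta_4\beta_8 & G(3,3,3) & \beta_2\beta_3^2\beta_6\\
G(4,2,2) & \beta_2^2\beta_6 & G(3,3,4) & \beta_2^2\beta_3^2\beta_4\beta_6\beta_9\\
G(4,2,3) & \beta_2^3\beta_3\beta_6\beta_{10} & G(3,3,5) & \beta_2^2\beta_3^3\beta_4\beta_5\beta_6\beta_9\beta_{12}
\end{array}
\]

\section{The Exceptional Groups}\label{sec-exc}

It remains to treat the six groups tabulated in Section \ref{sec-groups}. The list of maximal parabolic subgroups gives the numbers $m'$ below. The row for $G_{34}$ uses the result for $G_{33}$, whose proof does not involve $G_{34}$.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|l|l|l}
W & \tau & \prod_d \beta_d^{m'} & \text{new } d & \text{undecided } d\\ \hline
G_{24} & t^{21} & \beta_2^2\beta_3\beta_4 & 6,14 & 2\\
G_{27} & t^{15} & \beta_2^2\beta_3\beta_4\beta_5 & 6,10,30 & 2\\
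G_{29} & t^{20} & \beta_2^3\beta_3\beta_4\beta_6\beta_8 & 5,10,20 & 2,4\\
G_{31} & t^{30} & \beta_2^3\beta_3\beta_4\beta_6\beta_{10} & 5,30 & 2,3,6,10\\
G_{33} & t^{45} & \beta_2^4\beta_3^2\beta_4^2\beta_5\beta_6\beta_9 & 10,18 & 2,6\\
G_{34} & t^{42} & \beta_2^5\beta_3^3\beta_4^2\beta_5\beta_6\beta_8\beta_9\beta_{10}\beta_{12}\beta_{18} & 7,14,21,42 & 2,3,6
\end{array}
\]
If $\tau \neq 1$, then $m=m'$ by Lemma \ref{lem-basic}(d). If $m'=0$, then by (\ref{eqn-first}) we have $m=1$ when $\eta(W) \neq 0$ and $m=0$ otherwise. The values of $d$ with $m'=0$ and $\eta(W) \neq 0$ are read from (\ref{eqn-eta-exc}), and are listed as new. The undecided values are those with $\tau = 1$ and $m'>0$. They are settled by Propositions \ref{prop-two}, \ref{prop-level}, \ref{prop-local} and \ref{prop-34}, which complete the proof of Theorem \ref{thm-main}.

\begin{prop}\label{prop-two}
For each of the six groups, $m_W(2) = n$.
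\end{prop}
\begin{proof}
Here $\cL$ is trivial. For any $W$, the space $H^n(Y^\circ) = H^0(K)_0$ has weights at most $n+m$. It is pure of weight $2n$, since it embeds in the top cohomology of the mirror complement. Also $m \leq n$ by Lemma \ref{lem-basic}(d) and induction. Thus
\begin{equation}\label{eqn-top}
H^n(Y^\circ) \neq 0 \quad \Longrightarrow \quad m_W(2) = n.
\end{equation}
We check this non-vanishing directly; compare \cite{Leh}.

Let $c_i$ be the Betti numbers of $Y^\circ/\bC^*$, so that $\dim H^i(Y^\circ) = c_i + c_{i-1}$. By (\ref{eqn-eta-exc}), $\sum (-1)^i c_i = \sum u(j)$ is $2$ for odd $n$ and $0$ for even $n$. If $c_i = 0$ for $0<i<n-2$, it follows that $c_{n-1} = 1+c_{n-2}$, which is enough. We have $c_1=0$ because $\Delta$ is irreducible. So we need only that $H^2(Y^\circ) = 0$ for $G_{33}$ and $G_{34}$, and that $H^3(Y^\circ)=0$ for $G_{34}$.

Brieskorn's lemma \cite[Chapter 5]{OT} gives $H^i(Y^\circ) = \bigoplus H^i(Y_X^\circ)^{C_X}$, summed over the orbits of flats of codimension $i$. The types $A_2$, $A_1A_2$, $A_3$ and $G(3,3,3)$ contribute nothing, by (\ref{eqn-top}). The remaining types $A_1^2$ and $A_1^3$ lie in parabolic subgroups $A_3$ and $A_1A_3$. There some element exchanges two of the factors, and it acts on $H^i(Y_X^\circ)$ by $-1$.
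\end{proof}

The next lemma is proved in Section \ref{sec-app}.

\begin{lem}\label{lem-smooth}
The quartic invariant of $G_{29}$ and the sextic invariant of $G_{34}$ have no critical point except $0$.
\end{lem}

\begin{prop}\label{prop-level}
We have $m_{G_{29}}(4) = 2$ and $m_{G_{34}}(6) = 2$.
\end{prop}
\begin{proof}
In both cases $m'=1$, so $m \leq 2$. Apply Lemma \ref{lem-level} to the invariants of Lemma \ref{lem-smooth}. It gives
\[
m\,\kappa_V \geq \sum_X \kappa_X \eta(W_X),
\]
where $\kappa_V = 2$ for $G_{29}$ and $\kappa_V = 3$ for $G_{34}$. The values of $\eta$ are given by (\ref{eqn-eta-exc}), (\ref{eqn-eta-series}) and Proposition \ref{prop-B}.

For $G_{29}$ and $d=4$, $\eta$ equals $1$ on $B_2$, $A_3$ and $G(4,4,3)$, and vanishes on all other parabolic subgroups. So $2m \geq 3$. For $G_{34}$ and $d=6$, it equals $1$ on $G(3,3,3)$, $D_4$, $A_5$, $G(3,3,5)$ and $G_{33}$, and vanishes on all others. So $3m \geq 5$.
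\end{proof}

\begin{prop}\label{prop-local}
We have $m_{G_{31}}(10) = 2$ and $m_{G_{31}}(3) = m_{G_{31}}(6) = m_{G_{33}}(6) = 1$.
\end{prop}
\begin{proof}
In all four cases $m'=1$. Write $K_1 = \cF \oplus \bC_0^{\oplus a}$ and $K_2 = \bC_0^{\oplus c}$, where $\bC_0$ is not a constituent of $\cF$. We must decide whether $c = 0$, and we have
\begin{equation}\label{eqn-count}
\eta(W) = \chi_0(\cF) + a + 2c.
\end{equation}
By Lemma \ref{lem-basic}(a),(b), the constituents of $\cF$ come from the irreducible proper parabolic subgroups with $m=1$.

\textit{The case $G_{31}$, $d=10$.} The only such subgroup is $G(4,2,3)$, and $K_1(G(4,2,3)) = \bC_0$ by (\ref{eqn-first}). Its stratum is a free orbit of $\bC^*/\mu_4$ by (P1), and $\tau=1$. So $\cF$ comes from the constant sheaf on this stratum, and $\chi_0(\cF) = -1$. As $\eta(W)=1$, we get $a+2c=2$.

If $c=0$, then $\bC_0^{\oplus 2}$ is a quotient of $K$. This contradicts Lemma \ref{lem-degree}(a), since $\nu(W) = 8$ and the invariants of degree $8$ form a line. So $c=1$.

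\textit{The case $G_{31}$, $d=3$.} The subgroups are $A_2$, $A_3$ and $G(4,2,3)$. We have $K_1(A_2) = \bC_0$. For $G(4,2,3)$ we have $\tau = t^{15} = -1$, so $\bC_0$ does not occur. The sheaf $K_1(A_3)$ is the sum of copies of $\bC_0$ and a rank one intersection complex on the line of type $A_2$. Since $\eta(A_3) = -1$, there are no copies of $\bC_0$ and the local system on the line is trivial.

Thus $\cF = \IC(S_X,\cM)$, where $X$ is a plane of type $A_2$ and $\cM$ has rank one. The local system $\cM$ extends across the lines of type $A_3$. It is non-trivial, by Lemma \ref{lem-basic}(c) applied in $G(4,2,3)$.

By (P1), the group $C_X/\mu_4$ has order six and acts faithfully on $\bP(X)$. It preserves two sets of three points, given by the lines of types $A_1A_2$ and $G(4,2,3)$. So it is dihedral, and its non-free orbits are these two sets and one orbit of size two. Let $U \subset X/C_X$ lie over the complement of these three orbits.

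Then $U$ is a principal $\bC^*/\mu_4$-bundle over $\bP^1$ minus three points. Since $\tau=1$ for $G_{31}$, the local system $\cM$ on $U$ is pulled back from a non-trivial one on the base. Hence $\dim H^1(U,\cM) = 1$, and $\chi_0(\cF) \geq -1$ by (\ref{eqn-stalk}). As $\eta(W) = -1$, equation (\ref{eqn-count}) gives $c=0$.

\textit{The two cases with $d=6$.} In $G_{31}$ the subgroups are $Q = G(4,2,2)$ and $Q' = G(4,2,3)$. In $G_{33}$ they are $Q = G(3,3,3)$, $Q'=G(3,3,4)$ and $D_4$. By (\ref{eqn-first}), $K_1(Q)$ and $K_1(D_4)$ both equal $\bC_0$.

In the decomposition (\ref{eqn-push}) for $Q'$, only one summand has $K_1 \neq 0$. It has $\ep = q^{-1}$ for $G(4,2,3)$ and $\ep = q^{-2}$ for $G(3,3,4)$. Its monodromy (\ref{eqn-tau-B}) is
\[
t' = t^6\ep^3 = -1, \qquad \text{respectively} \qquad t' = t^{12}\ep^4 = \ep, \text{ of order three.}
\]
So $\bC_0$ is not a constituent of $K_1(Q')$. Moreover, the rank one local system $\cM$ on the stratum $S_X$ of type $Q$ has monodromy $t'$ around the lines of type $Q'$.

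By (P1), (P2) and (\ref{eqn-list}), $S_X \subset X/C_X$ is the complement of the discriminant of $A_2$, and $\cM = \cL_{t'}$. The order of $-t'$ is $1$ or $6$, and $m_{A_2}(1) = m_{A_2}(6) = 0$. So on $X/C_X$ the intersection complex of $\cM$ is $K(A_2,\cL_{t'})$, and it has $\chi_0 = 0$.

For the line of type $D_4$ in $G_{33}$ we have $\nu(D_4) = 0$, and $|C_X| = 6$ does not divide $\nu(G_{33}) = 10$. Away from the origin $K_1$ is a semisimple quotient of $K$. So by Lemma \ref{lem-degree}(b) the local system on this line is non-trivial, and this constituent also has $\chi_0=0$.

Hence $\chi_0(\cF)=0$ for both groups. Since $\eta(G_{31}) = 0$ and $\eta(G_{33}) = 1$, equation (\ref{eqn-count}) gives $c=0$.
\end{proof}

\section{The Root $-5/6$ for $G_{34}$}\label{sec-34}

In this section $W = G_{34}$ and $d=3$. Thus $t$ has order six and $m'=3$. We write $\cF^\vee$ for the Verdier dual of $\cF$.

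\begin{lem}\label{lem-vanish}
We have $H^{-2}(K_2^\vee)_0 = 0$.
\end{lem}
\begin{proof}
Only constituents whose support has dimension at least two can contribute. They come from the parabolic subgroups of rank at most four with $m \geq 2$. These have types
\[
A_1G(3,3,3), \qquad G(3,3,4), \qquad A_2^2, \qquad G(3,3,3).
\]
For the first type $\bC_0$ is not a constituent of $K$, since $K(A_1)$ is simple. For $G(3,3,4)$, the summands of (\ref{eqn-push}) with $K_2 \neq 0$ are the $K(\ep)$ with $\ep$ of order three. Their monodromy is $t^{12}\ep^4 = \ep \neq 1$, so $\bC_0$ is not a constituent of $K_2(G(3,3,4))$.

Let $X$ have type $A_2^2$. The local system $\cM$ of $K_2$ on $S_X$ has rank one, and $W_X$ lies in a parabolic subgroup $A_5$. In $A_5$ the flat of type $A_2^2$ is a line, with $|C_X|=2$ and $\nu(A_2^2) = 0$, while $\nu(A_5) = 5$. As $m_{A_5}(3) = 2$, the sheaf $K_2(A_5)$ is a quotient of $K(A_5)$. So $\cM$ is non-trivial by Lemma \ref{lem-degree}(b). Hence $H^0(S_X,\cM^\vee) = 0$, as required by (\ref{eqn-stalk}).

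Let $X$ have type $G(3,3,3)$, and again let $\cM$ be the local system of $K_2$ on $S_X$. By (\ref{eqn-stalk}) it suffices to show that $H^1(S_X,\cM^\vee) = 0$. By (P3) and (\ref{eqn-list}), $S_X$ is the complement of the discriminant of $B_3$. Its fundamental group is the Artin group of type $B_3$. This has generators $\rho,\sigma_1,\sigma_2$, where $\rho$ commutes with $\sigma_2$, and $\sigma_1,\sigma_2$ generate the local fundamental group along the unique stratum whose transversal singularity is a cusp.

By (P2), that stratum comes from the lines of type $G_{33}$, and the $\sigma_i$ are loops around the planes of type $G(3,3,4)$. By the first paragraph and the comment after (\ref{eqn-eta-series}), the eigenvalues of $\sigma_2$ on $\cM$ have order three. The element $\zeta = (\sigma_1\sigma_2)^3$ commutes with $\sigma_1$ and $\sigma_2$. It is the loop $\theta \mapsto e^{\pi i\theta}\cdot y$ in the orbit space of $G_{33}$. By Lemma \ref{lem-basic}(c) it acts on $\cM$ by $t^{45} = -1$. Thus $\zeta-1$ and $\sigma_2-1$ are invertible on $\cM^\vee$.

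Let $\gamma$ be a $1$-cocycle with values in $\cM^\vee$. After subtracting a coboundary we may assume that $\gamma(\zeta)=0$. If $g$ and $h$ commute, then $(g-1)\gamma(h) = (h-1)\gamma(g)$. Taking $g=\zeta$ gives $\gamma(\sigma_1) = \gamma(\sigma_2) = 0$. Taking $g = \sigma_2$ then gives $\gamma(\rho)=0$. So $\gamma=0$.
\end{proof}

\begin{prop}\label{prop-34}
We have $m_{G_{34}}(3) = 4$.
\end{prop}
\begin{proof}
By Lemma \ref{lem-basic}(d) it is enough to prove $m \geq 4$. Put $Y^* = Y \setminus \{0\}$, and let $i$ be the inclusion of the origin.

The only proper parabolic subgroups with $m=3$ have type $G(3,3,5)$. So on $Y^*$, the quotient $K/K_{\leq 2} = K_3$ is a non-zero local system on the corresponding one-dimensional stratum, placed in degree $-1$. This stratum is a free orbit of $\bC^*/\mu_6$ by (P3), and $\tau = t^{42}=1$. So the local system is constant, of weight $n+2$. Since $H^1(\bC^*)$ has weight two, $H^0(Y^*,K_3)$ is non-zero and pure of weight $n+4$.

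The $\bC^*$-action contracts $Y$ to the origin. So for each $k$ we have $R\Gamma(Y,K_k) = i^*K_k$ and $R\Gamma_c(Y,K_k) = i^!K_k$. As $i^*K_k$ has no cohomology in positive degrees,
\[
H^1(Y^*,K_k) \cong H^2(i^!K_k) \cong H^2_c(Y,K_k).
\]
This space has weights at most $n+k+2$. It is dual to $H^{-2}(K_k^\vee)_0$, so it vanishes for $k=2$ by Lemma \ref{lem-vanish}. Hence $H^1(Y^*,K_{\leq 2})$ has weights at most $n+3$. The second map in the exact sequence
\[
H^0(Y^*,K) \longrightarrow H^0(Y^*,K_3) \longrightarrow H^1(Y^*,K_{\leq 2})
\]
is therefore zero. So the weight $n+4$ occurs in $H^0(Y^*,K) = H^n(Y^\circ,\cL_t) = H^0(K)_0$. The weights of this stalk are at most $n+m$, and thus $m \geq 4$.
\end{proof}

\section{Appendix: Proof of Lemmas \ref{lem-degree} and \ref{lem-smooth}}\label{sec-app}

\begin{proof}[Proof of Lemma \ref{lem-degree}]
Put $\alpha = \frac12+\frac1d$. Under the Riemann-Hilbert correspondence, $K$ is the right $\cD$-module $M = \Omega^n(Y^\circ)\,\Delta^{-\alpha}$. By Proposition \ref{prop-interval}, $b_W(-\alpha-k) \neq 0$ for all integers $k \geq 1$. So (\ref{eqn-bernstein}) shows that $M$ is generated by
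\[
\omega = \Delta^{-\alpha}\, dy_1 \cdots dy_n,
\]
where the $y_i$ are basic invariants. Let $\xi = \sum d_i y_i \partial_i$ be the Euler field. Say that an element $v$ of a right $\cD$-module has \textit{degree} $w$ if $v\xi = -wv$. For differential forms this is the usual degree, and $\cD$-linear maps preserve it. The degree of $\omega$ is $\sum d_i - 2N\alpha = -\nu(W)$.

(a) The sheaf $\bC_0$ corresponds to $\cD/\sum y_i\cD = \bC[\partial_1,\ldots,\partial_n]$, in which $\partial_i$ has degree $-d_i$. A map from $M$ to this module is determined by the image of $\omega$. That image lies in the part of degree $-\nu(W)$, whose dimension is that of the invariants of degree $\nu(W)$.

(b) Let $S = S_X$, and let $\iota$ be its closed embedding in $Y \setminus \{0\}$. The given quotient corresponds to $\iota_+\Omega^1_S$, and the image $\overline{\omega}$ of $\omega$ in it is non-zero.

Choose local coordinates $(x,y')$ as in (\ref{eqn-slice}). Then $\omega$ is a unit multiple of $\Delta_X^{-\alpha}\,dx\,dy'$, which has degree $-\nu(W_X) = 0$ for the Euler field of $Y_X$. In $\iota_+\Omega^1_S = \Omega^1_S[\partial_{y'}]$, the elements of degree zero for that field are exactly those of $\Omega^1_S$.

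So $\overline{\omega}$ is a non-zero regular $1$-form on $S = (X \setminus \{0\})/C_X$, of degree $-\nu(W)$ for $\xi$. Since $C_X$ acts on the line $X$ as the roots of unity of order dividing $|C_X|$, the degree of such a form is a multiple of $|C_X|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-smooth}]
The groups $G_{29}$ and $G_{34}$ are generated by $G(4,4,4)$ and $G(3,3,6)$ respectively, together with the reflection with root $(1,\ldots,1)$; see \cite{LT}. Let $\Pi$ be the product of the coordinates.

The quartic invariant of $G_{29}$ is a combination of $\sum x_i^4$ and $\Pi$. Comparing its values at $(1,0,0,0)$ and at the mirror image of this point, we find that it is $\sum x_i^4 - 12\,\Pi$. At a critical point, $x_i^4 = 3\Pi$ for all $i$. Then $\Pi^4 = 81\,\Pi^4$, so $\Pi=0$ and $x=0$.

In the same way, using the points $(1,0,\ldots,0)$ and $(1,1,0,\ldots,0)$, the sextic invariant of $G_{34}$ is
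\[
\sum_i x_i^6 - 10 \sum_{i<j} x_i^3x_j^3 - 180\,\Pi .
\]
Put $y_i = x_i^3$ and $\Sigma = \sum y_i$. At a critical point each $y_i$ is a root of $6y^2 - 5\Sigma y - 30\,\Pi$. Call the two roots $a$ and $b$, so that $a+b = 5\Sigma/6$ and $ab = -5\Pi$. We may suppose that $k$ of the $y_i$ equal $a$ and the others equal $b$, with $k \leq 3$. Then
\[
(6-5k)\,a = (24-5k)\,b.
\]
If $ab=0$, this gives $a=b=0$, so $x=0$. Otherwise $a/b$ equals $4$, $19$, $-\frac72$ or $-1$, for $k=0,1,2,3$ respectively. But $\Pi^3 = a^kb^{6-k}$ gives $(a/b)^{3-k} = -125$, which is false in each case.
\end{proof}

\end{document}
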